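\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{fact}[subsection]{Fact}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ad}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fv}{\mathfrak v}
\newcommand{\hG}{\widehat G}
\newcommand{\hM}{\widehat M}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

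\title[Poles of $L$-functions, $G_2$, and Maass forms]{Poles of Langlands--Shahidi $L$-functions, descent to $G_2$, and Galois extensions attached to Maass forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a pole at $s=1$ of a Langlands--Shahidi $L$-function of a split group forces almost all Satake parameters into the stabilizer of a generic vector. The Ramanujan conjecture is not assumed. For $E_7$ it follows that the cuspidal lifts from $G_2$ to $GL(7)$ are characterized, up to twist, by the exterior cube $L$-function alone. For a parabolic subgroup of $E_8$ the stabilizer is $S_5$, and we construct a quintic field whose Frobenius classes are the Satake parameters. We deduce a theorem of Deligne--Serre type for $GL(2)$ over any number field. For example, a Maass cusp form whose Hecke eigenvalues are integers of a number field, and whose Galois conjugates are automorphic, has eigenvalue $1/4$, and either the form or its symmetric fourth power is attached to an Artin representation.
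\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article is concerned with the principle, put forward by Langlands \cite{La}, that a pole of $L(s,\tau,r)$ at $s=1$ should mean that $\tau$ comes from a subgroup of the dual group fixing a vector in $r$. Let $G$ be a split semisimple group over a number field $F$ and let $P=MN$ be a maximal parabolic subgroup. Let $r_1,\dots,r_m$ be the graded pieces of the representation of $\hM$ on $\operatorname{Lie}\widehat N$. The group $\hM$ has an open orbit on $r_1$.

\begin{mainthm}\label{A}
Let $\tau$ be a unitary, globally generic, cuspidal automorphic representation of $M(\ad)$ such that $L^S(s,\tau,r_1)$ has a pole at $s=1$. Then the stabilizer in $\hM$ of a point of the open orbit is reductive, and it contains a conjugate of the Satake parameter $c(\tau_v)$ for almost all $v$.
\end{mainthm}

Each $r_i$ is the representation $r_1$ for another split group, so this covers all the Langlands--Shahidi $L$-functions of split groups.

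Our starting point was the case $G=E_7$. The local parameterization for $G_2$ of Harris, Khare and Thorne \cite{HKT} rests on the descent theorem of Hundley and Liu \cite{HL}. That theorem assumes both a pole of the exterior cube $L$-function and that the Satake parameters lie in $G_2(\CC)$. The second hypothesis can now be removed.

\begin{mainthm}\label{B}
Let $\Psi$ be a unitary cuspidal automorphic representation of $GL(7,\ad)$ with central character $\omega$. Then $L^S(s,\Psi,\wedge^3)$ has a pole at $s=1$ if and only if $\omega^3=1$ and $\Psi\otimes\omega^{-1}$ is the weak lift of a globally generic cuspidal automorphic representation of $G_2(\ad)$.
\end{mainthm}

When the stabilizer is finite, descent means constructing a number field. Let $\rho_5$ be the irreducible $5$-dimensional representation of $S_5$ of determinant $1$, and let $\rho_4$ be the twist by $\sgn$ of the standard $4$-dimensional representation.

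\begin{mainthm}\label{C}
Let $\pi_5$, $\pi_4$ be unitary cuspidal automorphic representations of $GL(5,\ad)$, $GL(4,\ad)$ such that $L^S(s,\pi_5\times\pi_4,\wedge^2\otimes\mathrm{std})$ has a pole at $s=1$. Then there are a Hecke character $\chi$ and a continuous homomorphism $\theta:\Gamma_F\to S_5$, with image containing $A_5$, such that for almost all $v$
\[
c(\pi_{5,v})=\chi(v)\,\rho_5(\theta(\Frob_v)),\qquad c(\pi_{4,v})=\chi(v)^{-2}\rho_4(\theta(\Frob_v)).
\]
\end{mainthm}

There is no hypothesis at the infinite places, so this applies to forms that contribute to no cohomology group. Let $\pi$ be a cuspidal automorphic representation of $GL(2,\ad)$ whose central character $\omega$ has finite order. We call $\pi$ \emph{integral} if there is a number field $E\subset\CC$ such that
\begin{itemize}
\item $\tr c(\pi_v)\in\cO_E$ for almost all $v$;
\item for each $\sigma\in\operatorname{Aut}(\CC)$ there is a cuspidal $\pi^\sigma$ with $c(\pi^\sigma_v)=\sigma(c(\pi_v))$ for almost all $v$.
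\end{itemize}
Holomorphic newforms of weight one are integral. So is every eigenform in a finite-dimensional space of Maass cusp forms on which the diamond operators and the unitarily normalized Hecke operators act by integer matrices. Write $A^2(\pi)=\Sym^2\pi\otimes\omega^{-1}$ and $A^4(\pi)=\Sym^4\pi\otimes\omega^{-2}$, and likewise for Galois representations.

\begin{mainthm}\label{D}
If $\pi$ is integral, there is an irreducible Artin representation $\rho:\Gamma_F\to GL(2,\CC)$ such that one of the following holds.
\begin{enumerate}
\item The image of $\rho$ is solvable, and $\pi$ is attached to $\rho$.
\item The projective image of $\rho$ is $A_5$, and $A^4(\pi)$ is attached to $A^4(\rho)$. In particular $c(\pi_v)$ and $\rho(\Frob_v)$ have the same order in $PGL(2,\CC)$ for almost all $v$.
\end{enumerate}
In both cases $\pi$ is tempered at every place. If $F=\QQ$ and $\pi$ is generated by a Maass form of weight $0$, its Laplace eigenvalue is $1/4$.
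\end{mainthm}

In case (2) we do not prove that $\pi$ itself is attached to a two-dimensional representation. We show in \S\ref{final} that this follows from the strong Artin conjecture.

The proofs take place in the residual spectrum. The pole produces a square-integrable residue of an Eisenstein series on $G$. Its unramified components are unitary, and Theorem \ref{A} is extracted from the classification of the spherical unitary dual by a convexity argument. For Theorem \ref{C} we prove that the residue on $E_8$ has a non-zero Fourier coefficient attached to a rational point of the nilpotent orbit $E_8(a_7)$. Such a point determines a quintic algebra. A computation in $E_8(\mathbb F_q)$ then shows that this algebra has the required splitting at almost every prime. Theorem \ref{D} is reduced to Theorem \ref{C} by comparing Rankin--Selberg moments with Siegel's lower bound for the trace of a totally positive algebraic integer.

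Much earlier work lies behind these arguments. The use of unitarity of residues to exclude poles is due to Kim \cite{K99}, and Ciubotaru and Harris \cite{CH} applied the spherical unitary dual to Satake parameters over function fields. Quintic algebras were found in the relevant orbit by Wright and Yukie \cite{WY}. Their role here is modelled on that of cubic algebras for $G_2$ in \cite{JR, GGJ}. Our method of forcing a large Fourier coefficient is in the spirit of \cite{JLS}, and the passage to the residue field follows an idea of \cite{BM97}.

For holomorphic forms of weight one, Deligne and Serre \cite{DS} construct $\rho$ from congruences with forms of higher weight. No such congruences are known for Maass forms. Sarnak \cite{Sa} introduced the method of moments and treated $E=\QQ$, and Brumley \cite{Br} treated quadratic fields other than $\QQ(\sqrt5)$; only solvable groups arise there. For $\QQ(\sqrt5)$, Booker \cite{Bo}, using Ramakrishnan's study of the fibres of the symmetric cube (see \cite{Ra08}), derived consequences of the existence of $\rho$ without constructing it.

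\subsection*{Notation}
We write $\ad$ for the ad\`eles of $F$, $\Gamma_k$ for the absolute Galois group of a field $k$, and $q=q_v$ for the order of the residue field at $v$. The set $S$ is a sufficiently large finite set of places. An automorphic representation is \emph{attached} to a Galois representation if Satake parameters and Frobenius classes agree almost everywhere. For a semisimple $c\in\hG$, $X(c)$ is the irreducible spherical representation of $G(F_v)$ with parameter $c$. If $X(c)$ is generic, then $q^{\pm1}$ is not an eigenvalue of $c$ on $\widehat\fg$ \cite{Li}. A semisimple element of a reductive Lie algebra is \emph{real} if it is conjugate into the real span of the cocharacters of a maximal torus.

\section{Spherical unitary representations}

Let $\fl$ be the Lie algebra of a complex reductive group. Let $U(\fl)$ be the set of real $\chi\in\fl$ for which the spherical module with central character $\chi$ of the graded affine Hecke algebra of $\fl$ is unitary. Let $U_0(\fl)$ be the subset on which $\operatorname{ad}\chi$ does not have the eigenvalue $1$. Elements of these sets have no central component, and both sets are products over the simple factors of $\fl$. We need the following parts of the classification.

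\begin{fact}\label{dual}
\begin{enumerate}
\item \textup{(\cite{BM93})} Let $t\in\widehat T$ be compact, let $\chi\in\operatorname{Lie}\widehat T$ be real, and let $\fl=\widehat\fg^{\,t}$. If $X(tq^{-\chi})$ is unitary, then $\chi\in U(\fl)$.
\item \textup{(\cite{Ba, Ci}, \cite[Theorem 1.3, \S6.4.1]{BC})} Let $\fl$ be simple, let $\chi\in U(\fl)$, and let $\fl_i$ be the eigenspaces of $\chi$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e$ in the open orbit of the centralizer of $\chi$ on $\fl_1$, with $h\in\fl_0$, and with $f\in\fl_{-1}$. Let $\fz$ be the centralizer of the triple. Then $\chi-h/2\in U_0(\fz)$, unless $\fl=\mathfrak e_8$ and $e$ is of type $4A_1$. In that case $\fz=\mathfrak{sp}(8)$, and the standard coordinates $x_i$ of $\chi-h/2$ satisfy $\sum|x_i|<2$.
\item \textup{(\cite[\S3]{BC})} Let $\fz$ be simple and $\chi\in U_0(\fz)$.
\begin{enumerate}
\item Every root satisfies $|\alpha(\chi)|<2$. In types $A$ and $C$, $|\alpha(\chi)|<1$.
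\item In types $B$ and $D$, let $x_1\le\dots\le x_n$ be the absolute values of the standard coordinates of $\chi$. Then $x_n<1$. If $x_j+x_{j+1}>1$, then $x_j<1-x_l<x_{j+1}$ for some $l<j$.
\item The number of roots with $\alpha(\chi)>1$ is even. In type $E_6$ it is at most $2$.
\end{enumerate}
\end{enumerate}
\end{fact}

Part (1) is stated in \cite{BM93} for adjoint groups. The general case reduces to this by restricting to the simply connected cover and inducing to the adjoint group. Part (3) is read from the explicit lists of unitary regions. The parity assertion is the positivity of the Hermitian form on the sign representation.

\begin{prop}\label{local}
Let $t\in\widehat T$ be compact and let $\lambda,\nu\in\operatorname{Lie}\widehat T$ be real. Suppose that for every root $\alpha$:
\begin{enumerate}
\item $\alpha(\lambda)\in\ZZ$;
\item if $\alpha(\lambda)\ne0$, then $|\alpha(\nu)|<1$;
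\item if $\alpha(\lambda)=0$ and $\alpha(t)=1$, then $|\alpha(\nu)|\ne1$.
\end{enumerate}
If $X(tq^{-\lambda-\nu})$ and $X(tq^{-\lambda+\nu})$ are both unitary, then there is an $\mathfrak{sl}_2$-triple $(e,2\lambda,f)$ centralized by $t$ and $\nu$.
\end{prop}

\begin{proof}
Let $\fl=\widehat\fg^{\,t}$, so that $\lambda\pm\nu\in U(\fl)$. By (1)--(3), for $i=0,\pm1$ the $i$-eigenspaces of $\lambda+\nu$ and of $\lambda-\nu$ on $\fl$ both equal the $i$-eigenspace $\fl_i$ of $\lambda$ on the centralizer $\fl^\nu$. Choose $e$ in the open orbit on $\fl_1$ and complete it to a triple with $h\in\fl_0$ and $f\in\fl_{-1}$. Let $\fz\subset\fl$ be the centralizer of the triple and put $\mu=\lambda-h/2$. Then $\mu$ and $\nu$ are commuting real elements of $\fz$, and the eigenvalues of $\mu$ on $\fz$ are integers. We must show that $\mu=0$. Its central component vanishes, so we may assume that $\fl$ is simple. Fact \ref{dual}(2) applies to both $\mu+\nu$ and $\mu-\nu$.

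In the exceptional case, the weight $3$ space of $h$ is the standard representation of $\mathfrak{sp}(8)$. As $\lambda$ has integer eigenvalues, the four coordinates of $\mu$ lie in $\frac12+\ZZ$. But $\mu$ is the midpoint of two points of the convex set $\sum|x_i|<2$, a contradiction.

Thus $\mu\pm\nu\in U_0(\fz)$. We may now assume that $\fz$ is simple; suppose $\mu\neq0$. Taking midpoints in (3a) gives $|\alpha(\mu)|<2$ for all roots of $\fz$, so $\mu$ is minuscule. In the same way (3a) excludes types $A$ and $C$, and (3b) excludes the coweight $(1,0,\dots,0)$ in types $B$ and $D$. There remain the spin coweights of $D_n$ and the minuscule coweights of $E_6$ and $E_7$.

In type $D_n$ we may take $\mu=(\frac12,\dots,\frac12)$ and $\nu=(\delta_1,\dots,\delta_n)$ with $|\delta_1|\le\dots\le|\delta_n|$. By (3b), $|\delta_n|<\frac12$. No root equals $1$ on $\mu+\nu$, so $\delta_1+\delta_2\ne0$. After changing the sign of $\nu$ we have $\delta_1+\delta_2>0$. Then $\frac12+\delta_1$ and $\frac12+\delta_2$ are consecutive coordinates of $\mu+\nu$ with sum greater than $1$, and no $\frac12-\delta_l$ with $l>2$ lies strictly between them. This contradicts (3b).

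In types $E_6$ and $E_7$, let $n_\pm$ be the number of roots exceeding $1$ on $\mu\pm\nu$. By (3a), $|\alpha(\nu)|<1$ whenever $\alpha(\mu)=\pm1$. So roots with $\alpha(\mu)=-1$ contribute to neither number, and each root with $\alpha(\mu)=1$ contributes to exactly one. The roots with $\alpha(\mu)=0$ contribute equally to both. Hence $n_++n_-\ge16$ for $E_6$, and $n_++n_-\equiv27\bmod2$ for $E_7$. Both contradict (3c).
\end{proof}

\section{Poles and Satake parameters}

Let $G$, $P$, $M$ be as in the introduction, and let $\tau$ be a unitary, globally generic, cuspidal representation of $M(\ad)$. Let $\lambda$ be the fundamental coweight of $\hG$ corresponding to $P$; it acts on $r_i$ by the scalar $i$. Let $E(s)$ be the Eisenstein series induced from $\tau$, normalized to have Satake parameters $c(\tau_v)q^{-s\lambda}$. We recall the following.

\begin{fact}\label{eis}
\begin{enumerate}
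\item \textup{(\cite[IV.3]{MW95})} The poles of $E(s)$ with $\operatorname{Re}s>0$ are simple, and the residues are square-integrable.
\item \textup{(\cite{Sh81, Sh88})} The intertwining term in the constant term of $E(s)$, and the Whittaker coefficient of $E(s)$, are respectively
\[
\prod_i\frac{L^S(is,\tau,r_i)}{L^S(1+is,\tau,r_i)}\qquad\text{and}\qquad\prod_iL^S(1+is,\tau,r_i)^{-1},
\]
multiplied by local terms at $S$ that can be chosen not to vanish at any given point.
\item \textup{(\cite[Theorem 5.1, Lemma 5.8]{Sh88})} For $v\notin S$ the eigenvalues of $r_i(c(\tau_v))$ have absolute value less than $q$. The Euler products $L^S(s,\tau,r_i)$ converge absolutely for $\operatorname{Re}s>2$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{residue}
Suppose that $E(s)$ has a pole at an integer $k\geq1$, and let $\Pi$ be an irreducible summand of the space of residues. Then $k=1$. For almost all $v$, $c(\tau_v)$ centralizes a triple $(e,2\lambda,f)$ and $\Pi_v$ is not generic.
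\end{lemma}

\begin{proof}
Write $c(\tau_v)=tq^{-\nu}$ with $t$ compact and $\nu$ real. For almost all $v$ we have $\Pi_v=X(tq^{-k\lambda-\nu})$, which is therefore unitary. Since $\tau_v$ is unitary, $tq^{-\nu}$ and $tq^{\nu}$ are conjugate in $\hM$. So $\Pi_v$ is also $X(tq^{-k\lambda+\nu})$. The same symmetry and Fact \ref{eis}(3) give hypothesis (2) of Proposition \ref{local} for $k\lambda$, and the genericity of $\tau_v$ gives hypothesis (3). Thus $c(\tau_v)$ centralizes a triple $(e,2k\lambda,f)$. Then $[\lambda,e]=e/k$, so $k=1$. Finally, the parameter of $\Pi_v$ acts on $e$ by $q^{-1}$.
\end{proof}

\begin{lemma}\label{two}
Each $L^S(s,\tau,r_i)$ is holomorphic and non-zero at $s=2$.
\end{lemma}

\begin{proof}
Replacing $\hG$ by the connected centralizer of $\exp(2\pi\sqrt{-1}\lambda/i)$, we may assume $i=1$. We use Fact \ref{eis}(2),(3). A pole at $s=2$ would give a pole of $E(s)$ at $s=2$. A zero would give a pole of $E(s)$ at $s=1$ whose residue has a non-zero Whittaker coefficient. Lemma \ref{residue} excludes both.
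\end{proof}

\begin{prop}\label{pole}
If $L^S(s,\tau,r_1)$ has a pole at $s=1$, then so does $E(s)$.
\end{prop}

\begin{proof}
At $s=1$ the other $L$-functions in the constant term are evaluated at integers $\ge2$, where they are finite and non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{pole} and Lemma \ref{residue}, almost every $c(\tau_v)$ centralizes a triple $(e,2\lambda,f)$. The representation theory of $\mathfrak{sl}_2$ gives $[\operatorname{Lie}\hM,e]=r_1$, so $e$ lies in the open orbit. Its stabilizer in $\hM$ is the centralizer of the triple, which is reductive.
\end{proof}

We will apply this when there is a surjection $\prod GL(n_j,\CC)\to\hM$ with central kernel. Pulling back cusp forms along the dual map $M\to\prod GL(n_j)$ then gives, as in \cite{Sh88}, a globally generic cuspidal $\tau$ whose Satake parameters are the images of the given ones.

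\section{The image of the lift from $G_2$ to $GL(7)$}

We use the theorem of Hundley and Liu in the form given in \cite[Theorem 3.1]{HKT}. It concerns a cuspidal representation of $GL(7,\ad)$ with almost all Satake parameters in $G_2(\CC)$, whose partial exterior cube $L$-function has a pole at $s=1$. It asserts that such a representation is the weak lift of a globally generic cuspidal representation of $G_2(\ad)$.

\begin{proof}[Proof of Theorem \ref{B}]
Take $G$ simply connected of type $E_7$ and $M$ of type $A_6$. Then $\hM=GL(7,\CC)/\mu_3$ and $r_1=\wedge^3$. The stabilizer in $GL(7,\CC)$ of a generic trivector is $G_2(\CC)\times\mu_3$. If there is a pole, Theorem \ref{A} gives $c(\Psi_v)=z_vg_v$ with $z_v^3=1$ and $g_v\in G_2(\CC)$. Taking determinants, $z_v=\omega(v)$. So $\omega^3=1$, and $\Psi\otimes\omega^{-1}$ satisfies both hypotheses of Hundley and Liu.

The converse is the computation in the proof of \cite[Corollary 3.2]{HKT}. On $G_2$ we have $\wedge^3=\mathrm{std}\oplus\Sym^2$. The standard $L$-function does not vanish at $s=1$, and the symmetric square $L$-function of a self-dual cuspidal representation of odd degree has a pole there.
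\end{proof}

\section{Unramified representations of $E_8$}\label{E8local}

In this section and the next, $G$ is of type $E_8$ and $M$ is of type $A_4+A_3$. We identify the root datum with its dual, so that $\lambda$ is both a character and a central cocharacter of $M$, with $\langle\lambda,\lambda\rangle=20$. Up to duality in each factor, the eigenspaces $\fg_1,\dots,\fg_5$ of $\lambda$ are the representations
\begin{equation}\label{grading}
\wedge^2\mathbf5\otimes\mathbf4,\qquad\mathbf5\otimes\wedge^2\mathbf4,\qquad\mathbf5\otimes\mathbf4,\qquad\wedge^2\mathbf5,\qquad\mathbf4
\end{equation}
of $SL(5)\times SL(4)$. In particular $\dim N=104$. The element $2\lambda$ belongs to a triple $(e,2\lambda,f)$ with centralizer $S_5$. Here $e$ lies in the orbit $E_8(a_7)$, which has dimension $208$ and is the Richardson orbit of $P$ \cite[\S13.1]{Ca}.

Let $k$ be a perfect field of characteristic zero or of large characteristic. Call $x\in\fg_{-1}(k)$ \emph{generic} if it lies in the open $M$-orbit. Its stabilizer in $M$ is then a $k$-form of $S_5$. Since $\operatorname{Aut}(S_5)=S_5$, this form is given by a homomorphism
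\[
\theta_x:\Gamma_k\to S_5,
\]
defined up to conjugacy. Given an additive character $\psi$, we use the Killing form to define a character of $N$ by $\psi_x(\exp Y)=\psi(\langle x,Y\rangle)$.

For $s\in S_5\subset\hG$ let $L_s$ be the centralizer of $s$ in $\hG$, with Weyl group $W_s\subset W$. Let $z(s)$ be the order of the centralizer of $s$ in $S_5$. We normalize the Springer correspondence so that the regular orbit gives the trivial representation. Let $\sigma_s$ be the truncated induction from $W_s$ to $W$ of the twist by $\sgn$ of the Springer representation of $e\in\operatorname{Lie}L_s$. It is the Springer representation of an orbit $\cO_s$ with trivial local system. These data are tabulated in \cite{So, Lu09}:
\[
\begin{array}{lllll}
s&(L_s,e)&\sigma_s&\cO_s&z(s)\\ \hline
1&E_8(a_7)&\phi_{4480,16}&E_8(a_7)&120\\
(12)&E_7(a_5)+A_1&\phi_{7168,17}&E_7(a_5)&12\\
(12)(34)&D_8(a_5)&\phi_{4200,18}&D_6(a_2)&8\\
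(123)&E_6(a_3)+A_2&\phi_{3150,18}&E_6(a_3)+A_1&6\\
(1234)&D_5(a_1)+A_3&\phi_{1344,19}&D_5(a_1)+A_2&4\\
(123)(45)&A_5+A_2+A_1&\phi_{2016,19}&A_5+A_1&6\\
(12345)&2A_4&\phi_{420,20}&A_4+A_3&5
\end{array}
\]
Let $R_s$ be the unipotent principal series representation of $G(\mathbb F_q)$ corresponding to $\sigma_s$.

\begin{fact}[{\cite[Ch.~13]{Ca}}]\label{table}
We have $\sigma_s\otimes\sgn\cong\sigma_s$. The representation $R_s$ lies in the family of $E_8(a_7)$, which is its wave front set, and its degree is a polynomial in $q$ with leading term $q^{104}/z(s)$. The closure of each $\cO_s$ contains $A_4+A_3$, which has dimension $200$. The five middle rows list all nilpotent orbits of dimension strictly between $200$ and $208$.
\end{fact}

The cohomology of the Springer fibre at $A_4+A_3$ is $\Ind_{W_M}^W1$ \cite{AL}. By \cite{BoM} it contains the Springer representation, with trivial local system, of every larger orbit. Hence
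\begin{equation}\label{contains}
\sigma_s|_{W_M}\text{ contains both }1\text{ and }\sgn.
\end{equation}

\begin{lemma}\label{finite}
Let $k=\mathbb F_q$ have large characteristic, let $x\in\fg_{-1}(k)$ be generic, and put $g=\theta_x(\Frob)$. An irreducible constituent of $\Ind_{P(k)}^{G(k)}1$ with a non-zero $(N(k),\psi_x)$-equivariant functional is of the form $R_s$ with $z(s)=z(g)$.
\end{lemma}

\begin{proof}
The rational orbits in $E_8(a_7)$ are indexed by the seven classes $g$, and $\Gamma_g=\Ind_{N(k)}^{G(k)}\psi_x$ is the corresponding generalized Gelfand--Graev representation. We use two results of Lusztig \cite[Theorem 11.2]{Lu92}; see also \cite[\S3]{GM}. First, a unipotent representation whose degree polynomial has degree less than $104$ occurs in no $\Gamma_g$. Second, the multiplicities $m(s,g)$ of $R_s$ in $\Gamma_g$ are related to the leading coefficient of its degree by
\begin{equation}\label{sum}
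\sum_g\frac{m(s,g)}{z(g)}=\frac1{z(s)}.
\end{equation}

By \eqref{contains}, each $R_s$ occurs in $\Ind_{P(k)}^{G(k)}1$, whose degree is monic of degree $104$. Since $\sum_s1/z(s)=1$, each $R_s$ occurs once and all other constituents have degree polynomials of smaller degree. The open Bruhat cell shows that $\Ind_{P(k)}^{G(k)}1$ contains the regular representation of $N(k)$, so $\sum_sm(s,g)\ge1$ for every $g$. Summing \eqref{sum} over $s$ shows that equality holds. No row of the square matrix $m$ is zero, so it is a permutation matrix. The lemma now follows from \eqref{sum}.
\end{proof}

Let $K=G(\cO_v)$, let $k$ be the residue field, and let $K_1=\ker(K\to G(k))$.

\begin{lemma}\label{Ktype}
If $R_{s'}$ occurs in $X(sq^{-\lambda})^{K_1}$, then $s'$ is conjugate to $s$.
\end{lemma}

\begin{proof}
Consider the standard module of the Iwahori--Hecke algebra attached to $(sq^{\lambda},e)$, twisted by the Iwahori--Matsumoto involution. Its restriction to the finite Hecke algebra corresponds to the representation
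\[
Y_s=\Ind_{W_s}^WH^*(\mathcal B^{L_s}_e)
\]
of $W$, where $\mathcal B^{L_s}_e$ is the Springer fibre for $L_s$; see \cite{KL} and \cite[\S5]{Re}. As $Y_s$ contains the trivial representation, the Iwahori invariants of $X(sq^{-\lambda})=X(sq^\lambda)$ are a constituent of this module. So $\sigma_{s'}$ occurs in $Y_s$. By its definition, $\sigma_s\cong\sigma_s\otimes\sgn$ also occurs in $Y_s$. In view of \eqref{contains}, it suffices to show that $Y_s|_{W_M}$ contains $\sgn$ exactly once.

For a parabolic subgroup $Q$ of $L_s$, the $\sgn$-isotypic part of $H^*(\mathcal B^{L_s}_e)$ under $W_Q$ is the cohomology of the variety of conjugates of $Q$ whose nilradical contains $e$ \cite{BoM}. The fixed locus of $s$ on $\hG/\widehat P$ is the disjoint union of the partial flag varieties $L_s/(L_s\cap w\widehat Pw^{-1})$ for $w\in W_s\backslash W/W_M$. Mackey's formula therefore identifies $\Hom_{W_M}(\sgn,Y_s)$ with the cohomology of the variety of $s$-stable conjugates of $\widehat P$ whose nilradical contains $e$. Since $\widehat P$ is the Jacobson--Morozov parabolic of the even element $e$, this variety is the single point $\widehat P$.
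\end{proof}

\begin{prop}\label{match}
Let $x\in\fg_{-1}(F)$ be generic and let $\psi$ be a non-trivial character of $\ad/F$. For almost all $v$ the following holds. If $s\in S_5$ and $X(sq^{-\lambda})$ has an $(N(F_v),\psi_x)$-equivariant functional $\ell$ that is non-zero on the spherical vector, then $z(s)=z(\theta_x(\Frob_v))$.
\end{prop}

\begin{proof}
We may assume that the residue characteristic is large and that $\psi_v$ has conductor $\cO_v$. We may also assume that $x$ is integral with generic reduction $\bar x$, and that its stabilizer is finite \'etale over $\cO_v$. Then $\theta_{\bar x}(\Frob)=\theta_x(\Frob_v)$.

Let $w$ be the spherical vector, let $a=\lambda(\varpi)$ for a uniformizer $\varpi$, and put $\ell'=\ell\circ a^{-1}$. Under $N(\cO_v)$ the functional $\ell'$ transforms by the inflation of a character $\psi_{\bar x}$ of $N(k)$. The vector $aw$ is fixed by $P^-(\cO_v)$, where $P^-$ is the opposite parabolic. By the Iwahori factorization, its average $w'$ over $N(F_v)\cap K_1$ is fixed by the whole preimage of $P^-(k)$ in $K$. Moreover $\ell'(w')=\ell(w)\ne0$. So $w'$ generates under $K$ a quotient of $\Ind_{P^-(k)}^{G(k)}1\cong\Ind_{P(k)}^{G(k)}1$ on which $\ell'$ is non-zero. Now apply Lemmas \ref{finite} and \ref{Ktype}.
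\end{proof}

\section{Construction of the quintic field}

We have $\hM=(GL(5,\CC)\times GL(4,\CC))/\{(a,a^{-2})\}$ and $r_1=\wedge^2\otimes\mathrm{std}$.

\begin{lemma}\label{stab}
The stabilizer of a generic vector of $r_1$ is conjugate to the image of $(\rho_5,\rho_4):S_5\to\hM$.
\end{lemma}

\begin{proof}
The character table gives $\wedge^2\rho_5=\rho_4\oplus\wedge^2\rho_4$, so $S_5$ fixes a non-zero vector of $r_1$. The open orbit is affine, so its complement is the zero set of a relative invariant; this is the null cone for $SL(5)\times SL(4)$. If the fixed vector lay in the null cone, $S_5$ would normalize its instability parabolic \cite{Ke}. This is impossible because $\rho_5$ and $\rho_4$ are irreducible. So the vector is generic, and $S_5$ embeds in its stabilizer, which has order $120$.
\end{proof}

Let $\pi_5,\pi_4$ be as in Theorem \ref{C}, with central characters $\omega_5,\omega_4$. By Theorem \ref{A}, their Satake parameters are almost all of the form $a_v\rho_5(s_v)$ and $a_v^{-2}\rho_4(s_v)$ with $s_v\in S_5$. Taking determinants, we find $a_v=\chi(v)$ for $\chi=\omega_5^{-3}\omega_4^{-2}$. After twisting by $(\chi^{-1},\chi^2)$ we may assume that
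\[
c(\pi_{5,v})=\rho_5(s_v),\qquad c(\pi_{4,v})=\rho_4(s_v),\qquad\omega_4(v)=\sgn(s_v).
\]
By Proposition \ref{pole} there is an irreducible residual representation $\Pi$ of $G(\ad)$ with $\Pi_v=X(s_vq^{-\lambda})$ for almost all $v$.

\begin{lemma}\label{five}
There are infinitely many $v$ at which $\Pi_v$ is a subquotient of a representation induced from a character of $P(F_v)$.
\end{lemma}

\begin{proof}
By Rankin--Selberg theory \cite{JS, Sh81}, the four irreducible characters of $S_5$ of degree $4$ or $5$ have Dirichlet mean $0$ on the $s_v$, and $(\tr\rho_4)^2$ has mean $1$. As $\rho_4\otimes\rho_4$ has constituents of degrees $1,4,5,6$, the character of degree $6$ also has mean $0$. The mean of $\sgn$ is $0$ or $1$. So the $s_v$ are equidistributed in $S_5$ or $A_5$, and infinitely many are $5$-cycles.

For a $5$-cycle $s$, the element $e$ is regular in $L_s$. So $\lambda$ is the half sum of the positive coroots of $L_s$. The group $L_s$ has a conjugate of $\hM$ as a Levi subgroup, and $s$ is central in it. Hence $sq^{-\lambda}$ is conjugate to the parameter of a character of $M(F_v)$.
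\end{proof}

We now recall some generalities on Fourier coefficients. A \emph{Whittaker pair} $(H,\varphi)$ consists of $H\in\fg(F)$, semisimple with rational eigenvalues, and $\varphi\in\fg(F)$ with $[H,\varphi]=-2\varphi$. It is \emph{neutral} if it extends to an $\mathfrak{sl}_2$-triple. Let $\fg^H_{>1}$, $\fg^H_1$, and so on denote sums of eigenspaces of $H$, and let $\fg_\varphi$ be the centralizer of $\varphi$. For an automorphic form $\eta$, let $\cF_{H,\varphi}$ be its Fourier coefficient along $\exp(\fg^H_{>1}\oplus(\fg^H_1\cap\fg_\varphi))$ with respect to $\psi(\langle\varphi,\cdot\rangle)$. This is a function on $G(\ad)$.

\begin{fact}\label{fourier}
\begin{enumerate}
\item \textup{(\cite[Theorem C]{GGS})} If $\cF_{H,\varphi}\ne0$ for some $H$, then $\cF_{h,\varphi}\ne0$ for neutral $(h,\varphi)$.
\item \textup{(\cite[Theorem B]{GGKPS})} Suppose that the orbit of $\varphi$ has maximal dimension among those with a non-zero coefficient. Let $(H,\varphi)$ and $(H',\varphi)$ be Whittaker pairs with $[H,H']=0$ and $\fg_\varphi\cap\fg^H_{\ge1}=0$. Then $\cF_{H,\varphi}$ is an integral transform of $\cF_{H',\varphi}$. If moreover $\fg_1^H=\fg_1^{H'}=0$, then
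\[
\cF_{H,\varphi}(g)=\int_{\fv(\ad)}\cF_{H',\varphi}(\exp(Y)g)\,dY,\qquad\fv=\fg^H_{>1}\cap\fg^{H'}_{<1}.
\]
\end{enumerate}
\end{fact}

\begin{lemma}\label{isotropic}
Let $\varphi\in\fg(F)$ be nilpotent, with orbit of dimension strictly between $200$ and $208$. Then the centralizer of an $\mathfrak{sl}_2$-triple over $F$ through $\varphi$ contains a non-trivial $F$-split torus.
\end{lemma}

\begin{proof}
Let $Z$ be the identity component of the centralizer. It is of type $2A_1$ for $D_6(a_2)$ and $A_5+A_1$, and of type $A_1$ for the other three orbits \cite[\S13.1]{Ca}. Write $V_n$ for the $n$-dimensional irreducible representation of $\mathfrak{sl}_2$. We claim that, over $\overline F$, the space $U=\Hom_{\mathfrak{sl}_2}(V_{10},\fg)$ is the sum of one standard representation for each factor of $Z$.
\begin{itemize}
\item For $E_7(a_5)$, use $\fg=\mathfrak e_7\oplus\mathfrak{sl}_2\oplus(\mathbf{56}\otimes\mathbf2)$ and $\mathbf{56}=V_{10}+2V_8+3V_6+3V_4$.
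\item For $D_6(a_2)$, use $\fg=\mathfrak{so}_{16}\oplus(\mathbf{32}\otimes\mathbf2)\oplus(\mathbf{32}'\otimes\mathbf2')$. Both $\mathbf{32}$ and $\mathbf{32}'$ restrict to $V_{10}+V_8+V_6+2V_4$.
\item For $D_5(a_1)+A_2$, decompose $\fg$ under the Levi subgroup $D_5+A_2$. We have $\mathbf{16}=V_8+V_6+V_2$. So $V_{10}$ occurs once in $\mathbf{16}\otimes\mathbf3$, once in its dual, and nowhere else. The centre of the Levi subgroup acts non-trivially on these.
\item For $E_6(a_3)+A_1$ and $A_5+A_1$, use $\fg=\operatorname{Lie}(G_2\times F_4)\oplus(\mathbf7\otimes\mathbf{26})$. The element is the sum of a long root vector of $G_2$ and an element of type $F_4(a_2)$, respectively $C_3$. We have $\mathbf7=V_2\otimes\mathbf2+\mathbf3$, and $\mathbf{26}$ is $V_9+V_7+2V_5$, respectively $V_9+V_5+V_6\otimes\mathbf2'$. This gives one copy of $V_{10}\otimes\mathbf2$. The algebra $\mathfrak f_4$ contributes nothing in the first case and $V_{10}\otimes\mathbf2'$ in the second.
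\end{itemize}
This proves the claim. The space $U$ is defined over $F$, and the stabilizer of a general rational vector is a non-trivial unipotent $F$-subgroup of $Z$. So $Z$ is isotropic.
\end{proof}

\begin{prop}\label{nonvanishing}
Let $0\ne\eta\in\Pi$. There is a generic $x\in\fg_{-1}(F)$ such that the $(N,\psi_x)$-Fourier coefficient of $\eta$ is non-zero.
\end{prop}

\begin{proof}
Let $(h,\varphi)$ be a neutral pair with $\cF_{h,\varphi}\ne0$, chosen so that the dimension $d$ of the orbit of $\varphi$ is maximal. By Fact \ref{fourier}(2), $\cF_{H',\varphi}\neq0$ for every Whittaker pair $(H',\varphi)$ with $[h,H']=0$.

At a place $v$ as in Lemma \ref{five}, $\Pi_v$ has a generalized Whittaker model for $\varphi$. By \cite[I.16, II.1.3]{MW87}, $\varphi$ lies in the closure of the Richardson orbit of $P$. So $d\le208$. If $d=208$, then $\varphi$ is of type $E_8(a_7)$, we may conjugate $h$ to $2\lambda$ over $F$, and we are done.

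The constant term of $\eta$ along $P$ is non-zero and cuspidal. Since the derived group of $M$ is $SL(5)\times SL(4)$, this constant term has a non-zero Whittaker coefficient on $M$. That coefficient is $\cF_{H,\varphi_0}$ for a suitable $H$ and a regular nilpotent $\varphi_0\in\operatorname{Lie}M$. Hence $d\ge200$.

Suppose that $200<d<208$. Let $y\neq0$ be the derivative of a cocharacter of the torus in Lemma \ref{isotropic}. For large $T$, the non-zero coefficient $\cF_{h+Ty,\varphi}$ factors through the constant term along the proper parabolic subgroup defined by $y$. The cuspidal support of $\eta$ lies on $M$, so the centralizer of $y$ is conjugate to $M$. Thus $\varphi$ is conjugate into $\operatorname{Lie}M$, and $d\le200$, a contradiction.

Suppose finally that $d=200$. We may take $\varphi=\varphi_0$ and $h\in\operatorname{Lie}M$. Put $H=h+\epsilon\lambda$ and $H^\pm=h\pm T\lambda$, with $\epsilon>0$ small and $T$ large. None of these has the eigenvalue $1$, because $h$ is even on $\operatorname{Lie}M$. By Fact \ref{fourier}(2), the non-zero function $\cF_{H,\varphi}$ is the integral of $\cF_{H^\pm,\varphi}$ over $\fv^\pm(\ad)$, where
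\[
\fv^+=\bigoplus_{i>0}\fg_{-i}\cap\fg^h_{\ge2},\qquad\fv^-=\bigoplus_{i>0}\fg_i\cap\fg^h_{\ge1}.
\]
We compute in two ways how it transforms on the left under $\lambda(u)$, $u\in\ad^\times$.

The function $\cF_{H^\pm,\varphi}$ factors through the constant term along $P$, respectively $P^-$. By \eqref{grading}, $\sum_{i>0}i\dim\fg_i=220$. Since $\eta$ is a residue at $s=1$, its constant term along $P$ transforms by a character of absolute value $|u|^{110-20}=|u|^{90}$. Along $P^-$ the absolute value is $|u|^{-90}$. Taking account of the Jacobians on $\fv^\pm$, we obtain
\[
90-\sum_{i>0}i\dim(\fg_i\cap\fg^h_{\le-2})=-90+\sum_{i>0}i\dim(\fg_i\cap\fg^h_{\ge1}).
\]
In other words $180=220-\sum in_i$, where $n_i$ is the dimension of the part of $\fg_i$ of $h$-weight $0$ or $-1$. This is the number of irreducible summands of $\fg_i$ under the principal $\mathfrak{sl}_2$ of $M$. From \eqref{grading} we find $(n_1,\dots,n_5)=(7,6,4,2,1)$, so $\sum in_i=44$. This is a contradiction.
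\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $\eta$ and $x$ as in Proposition \ref{nonvanishing}, and choose $g\in G(\ad)$ at which the Fourier coefficient is non-zero. Put $\theta=\theta_x$. For almost all $v$, $\eta$ is fixed by $G(\cO_v)$ and $g_v\in G(\cO_v)$. Evaluating the coefficient at $g$ then gives a functional on $\Pi_v$ as in Proposition \ref{match}. Therefore $z(s_v)=z(\theta(\Frob_v))$. By the table, $s_v$ and $\theta(\Frob_v)$ are conjugate, unless one has order $3$ and the other has order $6$.

The function $(\tr\rho_5)^2$ takes the same value on these two classes, and it has mean $1$ on the $s_v$. By the Chebotarev density theorem $\rho_5\circ\theta$ is irreducible, so the image of $\theta$ contains $A_5$. The character $\omega_4\cdot(\sgn\circ\,\theta)$ has order at most $2$, and it is trivial on $\Frob_v$ whenever $\theta(\Frob_v)$ has order prime to $3$. It therefore factors through the image of $\theta$. It is trivial, because elements of order prime to $3$ generate $A_5$ and $S_5$. So $s_v$ and $\theta(\Frob_v)$ have the same sign, which removes the ambiguity.
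\end{proof}

\section{Integral forms on $GL(2)$}

We now prove Theorem \ref{D}. Let $\pi$ be integral, and let $n$ be the order of $\omega$. We enlarge $E$ so that it is Galois over $\QQ$ and contains the $2n$-th roots of unity. Each $\pi^\sigma$ is unitary, because its central character has finite order.

The representations $\Sym^j\pi$ are automorphic for $j\le4$ \cite{GJ, KS1, K03}. By \cite[\S3.3]{KS2} they are all cuspidal, unless $\pi$ is dihedral or is a twist of a form attached to a tetrahedral or octahedral Artin representation. These cases are characterized by a non-trivial self-twist of $\pi$, $\Sym^2\pi$ or $\Sym^3\pi$, so they are preserved by $\pi\mapsto\pi^\sigma$.

In the tetrahedral and octahedral cases the twisting character has finite order, since $\omega$ does. In the dihedral case every $\pi^\sigma$ is tempered. Kronecker's theorem then shows that the eigenvalues of the $c(\pi_v)$ are roots of unity of bounded order, so the inducing character has finite order. In all three cases $\pi$ corresponds at every place to a solvable Artin representation, and the theorem holds.

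Assume from now on that $\Sym^j\pi^\sigma$ is cuspidal for $1\le j\le4$ and all $\sigma$. For a function $f$ of $v$ put
\[
\mean f=\lim_{s\to1^+}\Big(\sum_{v\notin S}f(v)q_v^{-s}\Big)\Big/\log\frac1{s-1}.
\]
By \cite{JS, Sh81}, the trace functions of non-isomorphic finite order twists of the $\Sym^j\pi^\sigma$, $0\le j\le4$, are orthonormal for this mean. Higher prime powers are negligible here. Indeed, if $\alpha_v$ is the larger Satake eigenvalue, then $\sum|\alpha_v|^8q_v^{-s}$ converges for $s>1$, and $|\alpha_v|<q_v^{1/9}$ \cite{KS2}.

Choose square roots $\delta_v$ of $\omega(v)$, and put
\[
b=\tr c(\pi_v)/\delta_v,\qquad x=b^2,\qquad u=x-1,\qquad y=x^2-3x+1.
\]
Then $x=|\tr c(\pi_v)|^2$ is a totally non-negative algebraic integer. The functions $u$ and $y$ are the traces for $A^2(\pi)$ and $A^4(\pi)$, and
\begin{equation}\label{moments}
\mean x=1,\qquad\mean{x^2}=2,\qquad\mean{x^3}=5,\qquad\mean{x^4}=14.
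\end{equation}

\begin{lemma}\label{rational}
For almost all $v$, either $x\in\ZZ$ or $x=(3\pm\sqrt5)/2$.
\end{lemma}

\begin{proof}
Let $d_2$ and $d_4$ be the numbers of isomorphism classes among the $A^2(\pi^\sigma)$ and among the $A^4(\pi^\sigma)$. Then $d_2\ge d_4$. Let a bar denote the average over $\operatorname{Gal}(E/\QQ)$. The functions $1,\bar u,\bar y$ are orthogonal, with $\mean{\bar u^2}=1/d_2$ and $\mean{\bar y^2}=1/d_4$.

By a theorem of Siegel \cite{Si}, a totally positive algebraic integer $x\ne1$ satisfies $\bar x\ge3/2$. Checking $x=0$ and $x=1$ directly, we see that for almost all $v$
\[
\bar x+\tfrac3{50}(1-2\bar u+2\bar y)^2+\tfrac1{18}(1-2\bar y)^2\ge\tfrac32.
\]
If $d_4\ge2$, the mean of the left side is at most $1+\frac3{10}+\frac16<\frac32$. So $d_4=1$, and $y\in\ZZ$ for almost all $v$. If $x$ is irrational, it is then a totally positive quadratic integer of trace $3$, which forces $x=(3\pm\sqrt5)/2$.
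\end{proof}

Suppose that $\sigma\in\operatorname{Gal}(E/\QQ)$ raises the $2n$-th roots of unity to the odd power $k$. We put $\pi_\sigma=\pi^\sigma\otimes\omega^{(1-k)/2}$. This has central character $\omega$ and traces $\delta_v\sigma(b)$.

\begin{lemma}\label{moved}
There is a $\sigma$ such that $A^2(\pi_\sigma)\not\cong A^2(\pi)$.
\end{lemma}

\begin{proof}
Otherwise $x\in\ZZ$ for almost all $v$. By \eqref{moments}, the non-negative function $x(x-1)(x-2)(x-3)$ has mean $0$. So the places with $x>3$ contribute nothing to the moments \eqref{moments}. It follows that $x=0,1,2,3$ with densities $\frac13,\frac12,0,\frac16$. In particular $\sqrt3\in E$; choose $\sigma$ with $\sigma(\sqrt3)=-\sqrt3$.

By \cite[Theorem 4.1.2]{Ra00}, forms with the same $A^2$ are twists of each other. So $\pi_\sigma=\pi\otimes\xi$ with $\xi^2=1$. We have $\xi(v)=1$ where $x=1$, and $\xi(v)=-1$ where $x=3$. Thus $\xi$ is non-trivial and has mean $0$. This forces $\xi(v)=-1$ where $x=0$, outside a set of density zero. Hence $y\xi=-1$ with density one, and $\mean{y\xi}=-1$. This contradicts orthogonality.
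\end{proof}

Fix such a $\sigma$, and write $\pi'=\pi_\sigma$, $b'=\sigma(b)$ and $x'=\sigma(x)$.

\begin{lemma}\label{cube}
We have $\Sym^3\pi\cong\Sym^3\pi'$.
\end{lemma}

\begin{proof}
Put $p(X)=X(X-1)(X-4)^2$ and $f=p(x)+p(x')-(x-x')^2$. By \eqref{moments} and orthogonality, $\mean f=1+1-2=0$. Lemmas \ref{rational} and \ref{moved} show that $\sigma(\sqrt5)=-\sqrt5$. So if $x$ is irrational, then $p(x)+p(x')=5=(x-x')^2$ and $f=0$. If $x\in\ZZ$, then $f=2p(x)\ge0$, with equality only for $x=0,1,4$.

The trace for $\Sym^3\pi$ is $\delta_v^3(b^3-2b)$. The number $b^3-2b$ is rational when $x$ is $0$, $1$, $4$ or $(3\pm\sqrt5)/2$. It follows that $|(b^3-2b)-(b'^3-2b')|^2$ is bounded by a constant multiple of $f$. So it has mean $0$, and the lemma follows from orthogonality.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{D}]
Put $\pi_5=A^4(\pi)=A^4(\pi')$ and $\pi_4=\pi\boxtimes\pi'^\vee$. The latter is cuspidal by \cite[Theorem M]{Ra00}, since $\pi$ and $\pi'$ are not dihedral and are not twists of each other. By Lemma \ref{cube} and the Clebsch--Gordan formula we have the identities of Satake parameters
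\begin{align*}
\wedge^2\pi_5\otimes\pi_4&=\pi_5\otimes\Sym^3\pi\otimes\omega^{-1}\otimes\pi'^\vee\\
&=\pi_5\otimes\Sym^3\pi'\otimes\omega^{-1}\otimes\pi'^\vee=\pi_5\otimes\big(\pi_5\oplus A^2(\pi')\big).
\end{align*}
So the $L$-function of Theorem \ref{C} is $L^S(s,\pi_5\times\pi_5)L^S(s,\pi_5\times A^2(\pi'))$, which has a pole at $s=1$. The central characters of $\pi_5$ and $\pi_4$ are trivial. Hence $\chi=1$ in Theorem \ref{C}, and $\theta$ has image $A_5$. Embed $A_5$ in $PGL(2,\CC)$ and lift $\theta$ to $\rho$ by Tate's theorem. Then $A^4(\rho)=\rho_5\circ\theta$, which proves (2).

For the last assertions, consider the quotient $Q(s)=\prod_{v\in S}L_v(s,\pi_5)/L_v(s,A^4(\rho))$. The two functional equations show that $Q(s)$ and $Q(1-s)$ differ by an exponential factor. Local factors of unitary generic representations have no poles in $\operatorname{Re}s\ge\frac12$, so $Q$ has no zeros or poles there, and therefore has none anywhere. The poles of the Artin factors lie on $\operatorname{Re}s=0$ or on the negative real axis. If $\pi_v$ were a complementary series of exponent $a>0$, then $L_v(s,\pi_5)$ would have a pole at $s=4a$. So $\pi$ is tempered. A Maass form of eigenvalue $\frac14+r^2$ gives a pole at $s=-2-4\sqrt{-1}\,r$, so $r=0$.
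\end{proof}

\section{Final remarks}\label{final}

The group $A_5$ has two conjugacy classes of embeddings in $PGL(2,\CC)$, and our construction does not distinguish them. Let $\rho,\rho'$ be corresponding lifts of $\theta$, and suppose that they are automorphic, as the strong Artin conjecture predicts. Taking exterior squares of $\pi_4$ and $\rho_4\circ\theta$ shows that $A^2(\pi)\boxplus A^2(\pi')$ is attached to $A^2(\rho)\oplus A^2(\rho')$. By \cite{JS} and \cite[Theorem 4.1.2]{Ra00}, $\pi$ is then attached to a finite order twist of $\rho$ or $\rho'$. Thus the strong Artin conjecture in dimension two implies that the integral cusp forms on $GL(2)$ are exactly those attached to irreducible Artin representations. Proofs of Artin's holomorphy conjecture have very recently been announced (see \cite{AH}); we have not verified them and do not use them.

Theorem \ref{D} does not assert that every Maass form of eigenvalue $1/4$ is integral. Likewise, Theorem \ref{A} locates the Satake parameters but does not in general construct an automorphic form on the smaller group. The exterior cube of $GL(8)$, where the connected stabilizer is $PGL(3)$, is a natural next case.

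\end{document}
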